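\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitionlemma}[theorem]{Definition and Lemma}
\newcommand{\remark}{\par\medskip\noindent{\sc Remark. }}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{{\Large Thurston's Theorem for Transcendental Entire Functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a postsingularly finite topological entire map is realized by an entire function if and only if it has no \emph{Levy cycle}, and that the realization is unique. No assumption is made on the growth of the map or on the number and type of its singularities.
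\end{abstract}

\tableofcontents

\section{Introduction}

The combinatorial study of polynomial parameter spaces depends on being able to realize prescribed critical orbits, and one would like to have the same tool for transcendental entire functions. For polynomials it is Thurston's theorem \cite{DH}, in the form due to Berstein and Levy (see \cite{BFH}): a postcritically finite topological polynomial is equivalent to a unique polynomial unless it has a Levy cycle.

For exponential maps, the corresponding results are known. F\"orster and Schleicher \cite{FS} showed that an external address and a potential determine a unique parameter with escaping singular value; these parameters form the parameter rays. The escaping endpoints were added in \cite{FRS}, using \cite{RS}. Maps with finite singular orbit, which are the landing points of the preperiodic parameter rays, were characterized by Hubbard, Schleicher and Shishikura \cite{HSS}. In each case the main difficulty is to keep the candidate maps from degenerating, and it is overcome by estimates that are special to the exponential function.

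Whether Thurston's theorem holds for all entire functions has been a basic open question in this program. To our knowledge, it has been proved only for certain explicit families \cite{HSS,Sh} and under restrictions on the number of singular or postsingular values \cite{P1,P2}. See also \cite{MPR} for approximation by polynomials, and \cite{Bo} for escaping orbits in explicit families. The general case has to include the wild functions obtained by quasiconformal folding \cite{Bi}.

In the present paper we answer the question in full (Theorem~\ref{main}): \emph{an entire Thurston map is realized, uniquely, if and only if it has no Levy cycle.} The map may have infinite order, infinitely many tracts, and critical points of unbounded degree. We do not treat infinite singular orbits, so the analog of \cite{FS} for arbitrary families is not settled here.

As usual, we look for a fixed point of the pullback map $\sigma$ on Teichm\"uller space. The earlier proofs estimate $\sigma$ along an orbit, which requires a bound on the degree or explicit knowledge of the function. We use a divergent orbit only to produce a measured foliation, by Karlsson's version of the Wolff lemma \cite{Ka1,Ka2}. All further estimates take place along Teichm\"uller rays from one fixed base point. There, a fixed curve or a fixed compact set meets only finitely many sheets of the map, and this replaces the bound on the degree. Closed leaves of the foliation are handled by adapting the comparison of short geodesics in \cite{DH}. Minimal components are handled by rescaling limits of quadratic differentials, an idea taken from \cite{HSS}. Both cases lead to a Levy cycle.

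\section{Thurston Maps}

\subsection{Notation and Definitions}

We write $g^{\circ m}$ for the $m$-th iterate of $g$, and $B_r(z)$ for the open disk of radius $r$ around $z$. All homeomorphisms preserve orientation.

\begin{definition}[Entire Thurston Maps]
An \emph{entire Thurston map} is a map $g=\varphi^{-1}\circ f\circ\psi$ of $\R^2$, where $f$ is a transcendental entire function and $\varphi,\psi:\R^2\to\C$ are homeomorphisms, together with a finite set $P\subset\R^2$ such that $g(P)\subset P$ and $\varphi(P)$ contains all singular values of $f$. If $\varphi$ and $\psi$ are isotopic relative $P$, we say that $f$ \emph{realizes} $(g,P)$.
\end{definition}

Fix such a pair $(g,P)$ and put $n:=|P|$. The points of $P$ are called \emph{marked}. Every iterate of $g$ is an entire Thurston map with the same marked set, and is an unbranched covering over $\R^2\sm P$.

Unless stated otherwise, a \emph{curve} is a simple closed curve in $\R^2\sm P$. It bounds a disk in $\R^2$, and it is \emph{essential} if this disk contains at least two marked points, but not all of them. There are at most $n-2$ disjoint, pairwise non-isotopic essential curves. A \emph{lift} of a curve $\gamma$ is a compact component of $g^{-1}(\gamma)$; it covers $\gamma$ with finite degree. Isotopies of $\gamma$ lift to isotopies of its lifts.

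\begin{definition}[Levy Cycles]
A \emph{Levy cycle} is a sequence of essential curves $\gamma_0,\gamma_1,\dots,\gamma_p=\gamma_0$ with $p\ge1$, pairwise disjoint or equal, such that each $\gamma_j$ with $j<p$ is isotopic to a lift of $\gamma_{j+1}$ of degree $1$.
\end{definition}

\begin{lemma}[Lifts of Curves]\label{lifts}
Let $\gamma'$ be a lift of $\gamma$ of degree $d$. Then the disk of $\gamma'$ is a component of the preimage of the disk of $\gamma$, and it is mapped properly with degree $d$. In particular, different lifts of $\gamma$ bound disjoint disks. If $\gamma'$ surrounds at least two marked points, then $\gamma$ is essential.
\end{lemma}

\begin{proof}
The first claims follow from the maximum principle. Suppose that $\gamma$ surrounds all of $P$. The component of the preimage of its exterior which is adjacent to $\gamma'$ is then a $d$-fold cover of a punctured disk. Hence it is the whole exterior of $\gamma'$, and $g$ has finite degree, a contradiction. If $\gamma$ surrounds at most one marked point, then $\gamma'$ surrounds at most one point of $g^{-1}(P)\supset P$.
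\end{proof}

Let $\T$ be the Teichm\"uller space of $\R^2\sm P$: the space of homeomorphisms $\varphi:\R^2\to\C$, up to isotopy relative $P$ and postcomposition with affine maps. It carries the Teichm\"uller metric $\dist=\frac12\log(\text{minimal dilatation})$, in which closed balls are compact.

\begin{definitionlemma}[The Pullback Map]\label{pullback}
For every $[\varphi]\in\T$ there is a homeomorphism $\psi$ such that $\varphi\circ g\circ\psi^{-1}$ is entire. Setting $\sigma[\varphi]:=[\psi]$ defines a map $\sigma:\T\to\T$ whose fixed points correspond to the realizations of $(g,P)$, up to affine conjugacy. It satisfies
\[
\dist(\sigma(\tau),\sigma(\tau'))<\dist(\tau,\tau')\qquad(\tau\ne\tau')\;.
\]
If $\sigma$ has a bounded orbit, then it has a unique fixed point, and every orbit converges to it.
\end{definitionlemma}

\begin{proof}
The construction is standard \cite{HSS,MPR}: one lifts quasiconformal maps and isotopies by $g$. Lifting preserves dilatation, so $\sigma$ does not increase distances. In case of equality, the lift of the Teichm\"uller map from $\tau$ to $\tau'$ would be a Teichm\"uller map. The pullback of the associated quadratic differential would then be a constant multiple of a differential of finite area. This is impossible, since $g$ has infinite degree.

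On the closure of a bounded orbit, $\dist(\tau,\sigma(\tau))$ attains its minimum, which must be zero. So there is a fixed point, and all orbits are bounded. A limit point of an orbit has the same distance from the fixed point as its image, so it is the fixed point.
\end{proof}

If $n\le2$, then $\T$ is a point and there are no essential curves. From now on we assume $n\ge3$.

\subsection{Extremal Length}

We collect the facts from Teichm\"uller theory that will be needed. A \emph{quadratic differential} on $\tau=[\varphi]$ is a holomorphic quadratic differential $q$ on $\C\sm\varphi(P)$ of finite area $\|q\|=\int|q|$. In flat coordinates $x+iy$, its \emph{vertical foliation} $\F$ has transverse measure $|dx|$, and its \emph{horizontal foliation} $\G$ has transverse measure $|dy|$. We denote geometric intersection numbers by $I$. The numbers $I(\beta,\F)$ and $I(\beta,\G)$ are the \emph{heights} of the curve $\beta$. A flat geodesic minimizes both of them, so the infimal flat length $\ell_q(\beta)$ satisfies
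\begin{equation}\label{flat}
\tfrac12\bigl(I(\beta,\F)+I(\beta,\G)\bigr)\le\ell_q(\beta)\le I(\beta,\F)+I(\beta,\G)\;.
\end{equation}
The foliation $\F$ decomposes the surface into finitely many cylinders of closed leaves and minimal components \cite{St}.

\begin{theorem}[Extremal Length]\label{ext}
Let $\tau\in\T$ and let $\F$ be a measured foliation.
\begin{enumerate}
\item\label{hm} There is a unique quadratic differential $q$ on $\tau$ with vertical foliation $\F$. Its area $\Ext_\tau(\F)$ is continuous in $(\tau,\F)$ and homogeneous of degree $2$ in $\F$. For an essential curve $\gamma$, the largest modulus of an annulus around $\gamma$ is $1/\Ext_\tau(\gamma)$.
\item\label{qi} If $\dist(\tau,\tau')\le t$, then extremal lengths and hyperbolic lengths on $\tau$ and $\tau'$ differ at most by the factor $e^{2t}$.
\item\label{dual} $\Ext_\tau(\F)=\sup_\beta I(\beta,\F)^2/\Ext_\tau(\beta)$, where $\beta$ runs over the essential curves.
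\item\label{gardiner} The function $\tau\mapsto\Ext_\tau(\F)$ is $C^1$. Its derivative in the direction of a Beltrami differential $\mu$ is $-2\Re\int\mu q$.
\item\label{gm} A point of $\T$ together with a nonzero quadratic differential is determined by the classes of the two foliations.
\end{enumerate}
\end{theorem}

For proofs, see \cite{HM,Ke,G,GM}; the statement on hyperbolic lengths is Wolpert's inequality.

A differential $q$ of area $1$ defines the \emph{Teichm\"uller ray} $\tau(t)$, $t\ge0$, on which $e^tx+ie^{-t}y$ are flat coordinates of a differential $q_t$. The ray is a unit speed geodesic with tangent vector $|q_t|/q_t$. The foliations of $q_t$ are $\F_t=e^t\F$ and $\G_t=e^{-t}\G$, so $\Ext_{\tau(t)}(\F)=e^{-2t}$.

\section{Construction of Entire Functions}

We will show that $g$ has a Levy cycle whenever $\sigma$ has no fixed point. Choose a base point $\tau_0\in\T$ and put $K:=\exp(2\dist(\tau_0,\sigma(\tau_0)))$.

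\subsection{The Limit Foliation}

\begin{proposition}[Existence of the Limit Foliation]\label{limit}
Suppose that $\sigma$ has no fixed point. Then there are Teichm\"uller rays $\tau^0,\tau^1,\tau^2,\dots$ starting at $\tau_0$ such that the vertical foliation $\F$ of the ray $\tau^0$ satisfies, for all $t\ge0$ and $m\ge0$,
\begin{align}
\Ext_{\sigma^{\circ m}(\tau^m(t))}(\F)&\le e^{-2t}\;,\label{mstep}\\
\Ext_{\sigma(\tau^0(t))}(\F)&\le Ke^{-2t}\;.\label{onestep}
\end{align}
\end{proposition}

\begin{proof}
Let $\tau_k:=\sigma^{\circ k}(\tau_0)$ and $r_k:=\dist(\tau_0,\tau_k)$. The sequence $(r_k)$ is unbounded by Lemma~\ref{pullback}. We consider only those $k$ for which $r_k\ge r_j$ for all $j\le k$. Let $\tau^m_k$ be the ray from $\tau_0$ through $\tau_{k-m}$, and let $\F^{(k)}$ be the vertical foliation of $\tau^0_k$. Then $\Ext_{\tau_k}(\F^{(k)})=e^{-2r_k}$.

Fix $t$ and $m$. For large $k$ we have $r_{k-m}\ge t$, and
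\begin{align*}
\dist\bigl(\sigma^{\circ m}(\tau^m_k(t)),\tau_k\bigr)&\le r_{k-m}-t\le r_k-t\;,\\
\dist\bigl(\sigma(\tau^0_k(t)),\tau_k\bigr)&\le r_k-t+\dist(\tau_{k+1},\tau_k)\le r_k-t+r_1\;.
\end{align*}
By Theorem~\ref{ext}(\ref{qi}), both inequalities hold for the rays $\tau^m_k$ and the foliation $\F^{(k)}$. Now pass to a subsequence along which the initial differentials of the rays $\tau^m_k$ converge for every $m$.
\end{proof}

The foliation $\F$ has a cylinder of closed leaves or a minimal component. The second case takes most of the work, and we postpone it to Section~\ref{sec_minimal}.

\begin{proposition}[Minimal Components]\label{minimal}
If the limit foliation $\F$ has a minimal component, then $g$ has a Levy cycle.
\end{proposition}

\subsection{Closed Leaves}

Here it is important that the right hand side of \eqref{mstep} does not depend on $m$.

\begin{lemma}[Lifts of Bounded Degree]\label{bounded}
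Suppose that $\F$ has a cylinder of closed leaves. Then there are an essential curve $\beta$ and a number $D$ such that, for infinitely many $m$, the curve $\beta$ has an essential lift of degree at most $D$ under $g^{\circ m}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the core curve of the cylinder and $w$ its transverse measure. By Theorem~\ref{ext}(\ref{dual}), we have $w^2\Ext(\gamma)\le\Ext(\F)$ everywhere on $\T$.

Fix $m$ and let $t$ be large. Let $X$ and $X'$ be the punctured planes representing $\tau^m(t)$ and $\sigma^{\circ m}(\tau^m(t))$, and let $F$ be the entire function corresponding to $g^{\circ m}$. It restricts to a covering $X''\to X$, where $X'':=F^{-1}(X)\subset X'$. By \eqref{mstep}, there is an annulus of modulus at least $w^2e^{2t}$ around $\gamma$ in $X'$. Hence there is a round annulus $A\subset X'$ around $\gamma$, centered at a marked point $a$, of modulus at least $w^2e^{2t}-O(1)$. We may assume that both of its boundary circles contain marked points.

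Cut $A$ along all circles around $a$ that pass through punctures of $X''$. Fix $L$ so large that primitive closed geodesics of length at most $\pi/L$ are simple and disjoint. Call one of the resulting annuli \emph{long} if its modulus exceeds $L$, and \emph{short} otherwise.

\emph{The short annuli have total modulus $O(e^t)$.} Choose a closed curve $\alpha$ in $\R^2\sm g^{-m}(P)$, independent of $t$, which intersects $\gamma$ essentially in $\R^2\sm P$. The family of closed curves homotopic to $g^{\circ m}(\alpha)$ has finite extremal length on $\tau_0$, and hence extremal length $O(e^{2t})$ on $X$. The hyperbolic area of $X$ is $2\pi(n-1)$, so this family contains a closed curve of hyperbolic length $O(e^t)$. Lifting the homotopy, we get a representative of $\alpha$ of the same length in $X''$, and it has to cross $A$.

On a short annulus, the hyperbolic metric of $X''$ is at least $c\,|dz|/|z-a|$, with $c=c(L)>0$. To see this, compare with the plane punctured at $a$ and at a puncture on the boundary of the annulus. The claim follows; the implied constant depends on $m$.

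\emph{The long annuli.} The core curve of a long annulus $B$ is not peripheral in $X''$, so it is homotopic to a geodesic of length at most $\pi/L$. This geodesic is a lift, of some degree $d$, of a simple closed geodesic $\beta$ in $X$. Denoting hyperbolic length by $\ell$, we obtain
\[
\operatorname{mod}B\le\frac{\pi}{d\,\ell_X(\beta)}\le\frac{\pi e^{2t}}{d\,\ell_{\tau_0}(\beta)}\;.
\]
Different long annuli give different, nested geodesics in $X''$. By Lemma~\ref{lifts}, they belong to different curves $\beta$. So there are at most $n-2$ long annuli.

For large $t$, one of them must therefore satisfy $d\,\ell_{\tau_0}(\beta)\le\pi n/w^2$, and the corresponding lift of $\beta$ is isotopic to $\gamma$. This bounds $d$ and leaves only finitely many isotopy classes for $\beta$, independently of $m$. One of these classes occurs for infinitely many $m$.
\end{proof}

The next step is purely topological.

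\begin{lemma}[From Bounded Degree to Levy Cycles]\label{chain}
If $\beta$ and $D$ are as in Lemma~\ref{bounded}, then $g$ has a Levy cycle.
\end{lemma}

\begin{proof}
Consider all lifts of $\beta$ under iterates of $g$ which have degree at most $D$ and surround at least two marked points. By Lemma~\ref{lifts}, they form a tree with finitely many vertices on each level. The tree is infinite, so it has an infinite branch, along which the degrees eventually stop growing. We thus obtain essential curves $\gamma_0,\gamma_1,\dots$ such that every $\gamma_{j+1}$ is a lift of $\gamma_j$ of degree $1$.

Lifting representatives in minimal position shows $I(\gamma_{j+1},\gamma_{l+1})\le I(\gamma_j,\gamma_l)$. Hence, for every $L$, the numbers $I(\gamma_{j+a},\gamma_{j+b})$ with $|a|,|b|\le L$ are independent of $j$ once $j$ is large.

Put $\gamma_{j-L},\dots,\gamma_{j+L}$ in general position, with minimal pairwise intersections. Let $U_{j,L}$ be the component of their union which contains $\gamma_j$, and let $H_{j,L}$ be the disk obtained by filling in a thin neighborhood of $U_{j,L}$. Its isotopy class depends only on the classes of the curves, because the subsurface filled by curves in minimal position is well defined (compare \cite{FM}).

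Now lift each of these curves along the chain. The lifts represent $\gamma_{j+1-L},\dots,\gamma_{j+1+L}$, and each is mapped homeomorphically. For large $j$ no intersection number drops, so over each intersection point of two curves lies exactly one intersection point of their lifts. Thus the lifts are in minimal position, and $g$ is injective on their union, hence on a neighborhood of it. By Lemma~\ref{lifts}, it follows that
\begin{equation}\label{hull}
\partial H_{j+1,L}\text{ is isotopic to a lift of }\partial H_{j,L}\text{ of degree }1\;.
\end{equation}
In particular, these curves are essential, and $|H_{j,L}\cap P|$ is eventually non-increasing in $j$. Let $N(L)$ be its eventual value. Since $N(L)$ is non-decreasing and bounded, we can fix $L$ with $N(L)=N(L+n)$.

Let $j$ be large and $0\le a,b\le n$, and put all curves involved in minimal position simultaneously. If $U_{j+a,L}$ and $U_{j+b,L}$ are disjoint, then so are the boundaries of their disks. Otherwise both disks lie in $H_{j+a,L+n}$, which contains no further marked points, so they are isotopic. Hence the $n+1$ essential curves $\partial H_{j+a,L}$ are disjoint up to isotopy, and two of them are isotopic. By \eqref{hull}, this gives a Levy cycle.
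\end{proof}

\subsection{The Realization Theorem}

Assuming Proposition~\ref{minimal}, we can now complete the argument.

\begin{theorem}[Thurston's Theorem for Entire Functions]\label{main}
An entire Thurston map $(g,P)$ is realized by an entire function if and only if it has no Levy cycle. In this case, the entire function is unique up to affine conjugacy, and every orbit of $\sigma$ converges to the corresponding fixed point.
\end{theorem}

\begin{proof}
If $\sigma$ has no fixed point, then the foliation of Proposition~\ref{limit} has a minimal component or a cylinder. By Proposition~\ref{minimal} or by Lemmas~\ref{bounded} and \ref{chain}, there is a Levy cycle.

Conversely, suppose that an entire function $f$ with marked set $P$ has a Levy cycle. Represent its curves by geodesics in $\C\sm P$. A lift of degree $1$ has the same length in $\C\sm f^{-1}(P)$, and hence strictly smaller length in $\C\sm P$. So the lengths decrease strictly around the cycle, which is absurd.

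Uniqueness and convergence are contained in Lemma~\ref{pullback}.
\end{proof}

As for polynomials, the obstruction can often be excluded by looking at the marked points alone.

\begin{corollary}[Unobstructed Portraits]\label{portraits}
Suppose that at most one point of $P$ lies on a periodic orbit without critical points. Then $(g,P)$ is realized by a unique entire function, up to affine conjugacy.
\end{corollary}

\begin{proof}
The marked points in each disk of a Levy cycle are not critical, and they are mapped injectively into the next disk. So they are periodic, and each disk contains at least two of them.
\end{proof}

\remark For example, take any transcendental entire function $f$ with finitely many singular values, and any homeomorphism $\chi$ such that all singular orbits of $\chi\circ f$ end at one common fixed point. Then $\chi\circ f$ is realized, no matter how $\chi$ winds the singular values around each other.

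\section{The Proof of the Proposition on Minimal Components}\label{sec_minimal}

The idea is as follows. At suitable times, a definite part of the area of the ray $\tau^0$ lies in pieces of bounded geometry. By \eqref{onestep}, each such piece survives on the pulled back surface, with the same cone angle at its outer end. We show that it is mapped there, in the limit, by a polynomial onto another piece. Some piece is periodic, and the cone angles force the degrees along its cycle to be $1$.

\subsection{Good Times}

We write $\tau(t):=\tau^0(t)$ and $\tau'(t):=\sigma(\tau(t))$. Let $q_t$, $\F_t$, $\G_t$ belong to the ray $\tau(t)$, let $f_t$ be the entire function from $\tau'(t)$ to $\tau(t)$, and put $\tilde q_t:=f_t^*q_t$.

We regard all $\tau'(t)$ as complex structures on one plane, obtained by stretching the flat structure $\tilde q_0$; then every $f_t$ is the same topological map, which we identify with $g$. The area form $dA:=|\tilde q_t|$ does not depend on $t$, and the path $\tau'(t)$ has tangent vector $\mu_t:=|\tilde q_t|/\tilde q_t$.

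Let $R_t$ be the quadratic differential on $\tau'(t)$ with vertical foliation $\F_t$, and let $Q_t$ be the one with horizontal foliation $\G_t$. By \eqref{onestep}, and because $\dist(\tau_0,\tau'(t))\le t+\frac12\log K$, we have
\begin{equation}\label{bothK}
\|R_t\|=\Ext_{\tau'(t)}(\F_t)\le K\;,\qquad\|Q_t\|=\Ext_{\tau'(t)}(\G_t)\le K\;.
\end{equation}

\begin{lemma}[Existence of Good Times]\label{times}
There are times $t_k\to\infty$ such that $q_{t_k}$ contains an embedded flat disk of radius bounded below, and
\begin{equation}\label{aligned}
\int\bigl(|R_{t_k}|-\Re\mu_{t_k}R_{t_k}\bigr)\to0\;,\qquad
\int\bigl(|Q_{t_k}|-\Re\mu_{t_k}Q_{t_k}\bigr)\to0\;.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{ext}(\ref{gardiner}),
\[
\frac{d}{dt}\|R_t\|=2\int\bigl(|R_t|-\Re\mu_tR_t\bigr)\;,\qquad
\frac{d}{dt}\|Q_t\|=-2\int\bigl(|Q_t|-\Re\mu_tQ_t\bigr)\;.
\]
Both integrands are non-negative. By \eqref{bothK}, both integrals are therefore integrable as functions of $t\in[0,\infty)$.

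Take a short horizontal segment in the minimal component. The first return map of the vertical leaves decomposes the component into a bounded number of rectangles, so one of them has area bounded below. It is no wider than the segment, and at some time $s$ it becomes a square. As the segment shrinks, we get a sequence $s_k\to\infty$. Choose $t_k\in[s_k,s_k+1]$ satisfying \eqref{aligned}.
\end{proof}

From now on we write $\tau_k,\tau'_k,q_k,\F_k,\dots$ for the objects at time $t_k$, and we pass to subsequences whenever convenient.

\subsection{Frames and Pieces}

Consider a sequence in $\T$. A \emph{frame} for it is a sequence of affine coordinates in which every marked point converges in $\C\cup\{\infty\}$, with at least two different finite limits. We denote the frame by $W$, and use the same letter for the plane punctured at the finite limits.

A \emph{core} of $W$ is a compact subsurface bounded by small loops around the punctures, including $\infty$. For large $k$, it defines a subsurface of $\R^2\sm P$. In particular, a curve $\alpha$ in $W$ defines curves $\alpha_k$ in $\R^2\sm P$. A large circle in $W$ defines the \emph{outer curves} of the frame.

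If two frames have the same marked points inside their outer curves, then they differ by an affine map in the limit, and we identify them. Otherwise these two clusters of marked points are nested or disjoint, and the outer curves can be chosen disjoint. Only finitely many different frames can occur.

A sequence of quadratic differentials of bounded area has a subsequence which converges locally uniformly on $W$. The limit has finite area, so it is rational with at most simple poles at the punctures. If it is nonzero, then $W$ has at least three finite punctures, and the limit has a cone angle $\vartheta\in\{\pi,2\pi,\dots\}$ at $\infty$.

\begin{definition}[Pieces]
A \emph{piece} is a frame $W$ for $(\tau_k)$ in which $q_k$ converges to a nonzero differential $q_W$.
\end{definition}

Every sequence of embedded flat disks of radius bounded below gives a piece. Indeed, choose coordinates in which the center of the disk is $0$ and $q_k(0)=1$. By Koebe's theorem, $|q_k|$ is then bounded below on a fixed neighborhood of $0$. So pieces exist by Lemma~\ref{times}.

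\begin{lemma}[Convergence of Heights]\label{heights}
Suppose that quadratic differentials $p_k$ of bounded area converge to $p$ in a frame $W$, and let $\alpha$ be an essential curve in $W$. Then the upper limit of either height of $\alpha_k$ for $p_k$ is at most the corresponding height of $\alpha$ for $p$. If $p\ne0$, the heights converge.
\end{lemma}

\begin{proof}
The first claim follows by using a fixed representative in $W$. For the second, choose representatives of $\alpha_k$ of bounded flat length which realize the heights up to $o(1)$. Fix a small $\delta>0$, let $\eps\ll\delta$, and use as core the complement of the flat $\eps$-disks of $p$ around the punctures. Lift the representatives to the covering surface associated with the fundamental group of the core. In this surface, the complement of the core consists of annuli.

Since the length is bounded, there are only $O(1/\delta)$ excursions that start on a $\delta$-circle and reach the $\eps$-circle. In each of them, the part between the first and the last point on the $\eps$-circle is homotopic into that circle. In $W$, we can replace this part by a homotopic arc of length $O(\eps)$, because loops around a puncture can be made arbitrarily short. The result represents $\alpha$ in $W$, and its heights exceed those of $\alpha_k$ by at most $O(\eps/\delta)+o(1)$.
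\end{proof}

\begin{lemma}[Pieces Survive the Pullback]\label{match}
For every piece $W$ there is a frame $W^*$ for $(\tau'_k)$ with the same outer curves up to isotopy, in which $Q_k$ converges to a differential $Q^*\ne0$ with $\vartheta(Q^*)=\vartheta(q_W)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be an essential curve in $W$. It has an annular neighborhood on which $|q_k|$ is bounded below, so $I(\alpha_k,\beta)\le C\ell_{q_k}(\beta)$ for all curves $\beta$, with $C$ independent of $k$ and $\beta$. By \eqref{flat}, \eqref{bothK} and Theorem~\ref{ext}(\ref{dual}),
\[
\ell_{q_k}(\beta)\le I(\beta,\F_k)+I(\beta,\G_k)\le2\sqrt{K\Ext_{\tau'_k}(\beta)}\;.
\]
Using Theorem~\ref{ext}(\ref{dual}) again, we see that $\Ext_{\tau'_k}(\alpha_k)\le4C^2K$. So $\alpha_k$ has bounded hyperbolic length on $\tau'_k$.

Apply this to a finite system of curves which fills $W$. Their geodesics on $\tau'_k$ have bounded length and connected union, so they lie in one component of the limit of $\tau'_k$ in the Deligne--Mumford compactification. This component is a frame $W^*$. Along a subsequence, the core of $W$ is embedded in $W^*$ in a fixed isotopy class.

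Let $R^*$ and $Q^*$ be the limits of $R_k$ and $Q_k$ in $W^*$. Both foliations of $q_W$ have positive height on some curve. By Lemma~\ref{heights}, applied to $q_k$ in $W$ and to $R_k,Q_k$ in $W^*$, neither $R^*$ nor $Q^*$ vanishes. By \eqref{aligned}, $\mu_k$ converges locally in measure both to $|R^*|/R^*$ and to $|Q^*|/Q^*$. Hence $R^*=cQ^*$ for a constant $c>0$.

It follows from Lemma~\ref{heights} and \eqref{flat} that $I(\alpha_k,\F_k)+I(\alpha_k,\G_k)$ has a positive limit for every essential curve $\alpha$ in $W^*$. For the boundary curves of the core of $W$, this sum tends to zero, since their $q_k$-lengths do. So these curves are peripheral in $W^*$. Thus the embedding identifies $W$ with $W^*$, and the outer curves correspond.

Under this identification, Lemma~\ref{heights} shows that $Q^*$ has the same horizontal foliation as $q_W$, and that $cQ^*$ has the same vertical foliation. By Theorem~\ref{ext}(\ref{gm}), $Q^*$ and $q_W$ differ by a stretch of the flat coordinates. This preserves cone angles.
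\end{proof}

\subsection{The Image of a Piece}

Fix $W$ and $W^*$ as in Lemma~\ref{match}. We write $\tilde q_k$ as a function in the coordinates of $W^*$, and denote Lebesgue measure in these coordinates by $\lambda$. The next lemma is the place where we use that all surfaces $\tau'_k$ come from one fixed flat surface.

\begin{lemma}[A Point of Bounded Geometry]\label{point}
There are points $z_k$ in a compact subset of $W^*$ such that $|\tilde q_k(z_k)|$ is bounded above and below, and $f_k(z_k)$ is the center of an embedded flat disk of $q_k$ of radius bounded below.
\end{lemma}

\begin{proof}
Let $h:=|Q_0/\tilde q_0|^{1/2}$, taken at time $t=0$. This is a fixed function in $L^2(dA)$. Stretching for time $t$ multiplies flat lengths by at least $e^{-t}$, so
\[
I(\beta,\G_t)\le e^{-t}\int_\beta|Q_0|^{1/2}\le\int_\beta h\,|\tilde q_t|^{1/2}
\]
for every curve $\beta$ that avoids the singular points of $\tilde q_t$. Choose a curve in $W^*$ of positive height for the horizontal foliation of $Q^*$, and a compact annulus $A\subset W^*$ around it. Integrating over the parallel curves in $A$ and using Lemma~\ref{heights}, we get
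\[
\int_Ah\,|\tilde q_k|^{1/2}\,d\lambda\ge c>0\qquad\text{for large }k\;.
\]

Choose a compact set $Y\subset\R^2$, independent of $k$, on which $h$ is bounded and outside of which $\int h^2\,dA$ is very small. By the Cauchy--Schwarz inequality, we may assume that $A\sm Y$ contributes at most $c/2$ to the integral. So $\int_{A\cap Y}|\tilde q_k|^{1/2}d\lambda$ is bounded below, while $\int_Y|\tilde q_k|\,d\lambda$ is the finite $dA$-area of $Y$. Hence there are a constant $C$ and sets $E_k\subset A\cap Y$, with $\lambda(E_k)$ bounded below, on which
\begin{equation}\label{comparable}
1/C\le|\tilde q_k|\le C\;.
\end{equation}

Since $Y$ is compact, $g$ is at most $N$-to-one on $Y$ for some $N$. The flat $\delta$-neighborhood of the zeros of $q_k$, the marked points and $\infty$ has area $O(\delta^2)$. By \eqref{comparable}, the part of $E_k$ which is mapped into it has measure $O(\delta^2)$. Fix a small $\delta$ and remove this part from $E_k$. By the Besicovitch covering theorem, there are $c'>0$ and points $z_k\in E_k$ such that
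\begin{equation}\label{density}
\lambda\bigl(E_k\cap B_r(z_k)\bigr)\ge c'r^2\qquad\text{for all }r\le1\;.
\end{equation}

The point $f_k(z_k)$ is the center of an immersed flat disk of radius $\delta$ without marked points. Lift this disk to a map $\psi_k:B_\delta(0)\to\C$ with $\psi_k(0)=z_k$ and $\psi_k^*\tilde q_k=d\zeta^2$. By \eqref{comparable}, $|\psi_k'(0)|$ is bounded above and below.

Suppose that the injectivity radius at $f_k(z_k)$ tends to zero. Then $f_k(z_k)$ lies on a closed flat geodesic of length $\eps_k\to0$, and $B_{\delta/4}(0)$ is wrapped around a flat cylinder of this circumference. Let $d_k\le\infty$ be the degree with which the geodesic is covered by the component of its preimage through $z_k$. The maps
\[
\zeta\mapsto\bigl(\psi_k(\eps_k\zeta)-z_k\bigr)/\eps_k
\]
are injective modulo a translation of length $d_k$, on disks that exhaust $\C$. By Koebe's theorem, they converge to a nonconstant entire function $\Psi$. We distinguish two cases.

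If $d_k\to\infty$, then $\Psi$ is injective and hence affine. Now $f_k\circ\psi_k$ has a period of length $\eps_k$, and each orbit of this period contains at most $N$ points of $\psi_k^{-1}(Y)$ near $0$. So for large $\Lambda$ and then large $k$, the set $Y$ has density $O(N/\Lambda)$ in $B_{\Lambda\eps_k}(z_k)$.

If $d_k$ is constant and finite, then $\Psi(\zeta)=ae^{b\zeta}+a'$ for some constants $a,a',b$. Thus $\tilde q_k(z_k+\eps_ku)\to b^{-2}(u-a')^{-2}$ locally uniformly for $u\ne a'$. The lower bound in \eqref{comparable} fails once $|u|$ is large, so $E_k$ has density $O(\Lambda^{-2})$ in $B_{\Lambda\eps_k}(z_k)$.

Both cases contradict \eqref{density}.
\end{proof}

\begin{lemma}[Polynomial Limits]\label{poly}
There are a piece $W'$ and a polynomial $\Phi$ of degree $d\ge1$ such that $f_k\to\Phi$ locally uniformly on $\C$, in the coordinates of $W^*$ and $W'$. Moreover, $Q^*$ is a positive multiple of $\Phi^*q_{W'}$.
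\end{lemma}

\begin{proof}
Let $W'$ be the piece given by the flat disks around $f_k(z_k)$. By Lemma~\ref{point} and Koebe's theorem, the inverse branches of $f_k$ through $z_k$ converge near $0\in W'$ to a univalent map $\psi$. By \eqref{aligned}, the meromorphic function $\psi^*Q^*/q_{W'}$ is positive almost everywhere. So it is a constant $c>0$.

All singular values of $f_k$ are marked. Hence, for large $k$, the inverse branches can be continued along any given path in $W'$. They are univalent on small disks, so they converge along the path, and $\psi^*Q^*=c\,q_{W'}$ holds for all continuations of $\psi$.

Consider two continuations of $\psi$ to a small disk $B\subset W'$. If their images overlap, then so do the images of the corresponding branches of $f_k^{-1}$ for large $k$. These branches then coincide, and so do their limits. Thus different continuations have disjoint images, each of $Q^*$-area $c\int_B|q_{W'}|$. Since $Q^*$ has finite area, there are only finitely many of them.

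Therefore $\psi$ defines an injective holomorphic map from a finite unbranched cover of $W'$ into $\C$. It extends over the punctures to an isomorphism onto the Riemann sphere. So its inverse, followed by the covering projection, is a rational map $\Phi$, and $f_k\to\Phi$ locally uniformly outside a finite set. The $f_k$ are entire. By the maximum principle, they converge on all of $\C$, and $\Phi$ is a polynomial.
\end{proof}

\subsection{The Levy Cycle}

\begin{proof}[Proof of Proposition \ref{minimal}]
Let $W$ be a piece, and let $W^*$, $W'$ and $\Phi$ be given by Lemmas~\ref{match} and \ref{poly}. The preimage of a large circle under $\Phi$ is a single curve which surrounds all finite punctures of $W^*$ and is mapped with degree $d$. So for large $k$, the outer curve of $W$ is isotopic to a lift of degree $d$ of the outer curve of $W'$. Comparing cone angles at $\infty$, we find
\[
\vartheta(q_W)=\vartheta(Q^*)=d\,\vartheta(q_{W'})\;.
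\]

Start with any piece and repeat this construction. After finitely many steps, a piece occurs for the second time. Cone angles are positive and finite, so the product of the degrees along this cycle is $1$, and hence every degree is $1$.

Now fix a large $k$. The outer curves of the pieces in the cycle are disjoint up to isotopy, and each is isotopic to a lift of degree $1$ of the next. Each surrounds at least three marked points, so all are essential by Lemma~\ref{lifts}. They form a Levy cycle.
\end{proof}

\end{document}
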